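# A finite family of graphs with a transcendental Turán exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Simonovits conjectured that the Turán number of every finite family of graphs is asymptotic to $\sigma n^\alpha$ with $\alpha$ rational. We disprove both the rationality of the exponent and the power law. There is a finite family $\mathcal F$ of connected bipartite graphs with $\mathrm{ex}(n,\mathcal F)=n^{\alpha-o(1)}$, where $\alpha$ is transcendental, and $\mathrm{ex}(n,\mathcal F)=o(n^\alpha)$. This follows from a general theorem that converts pattern-avoidance problems over finite fields, including partite hypergraph Turán problems, into Turán problems for finite families of graphs.

## 1. Introduction

Let $\mathrm{ex}(n,\mathcal F)$ be the largest number of edges in an $n$-vertex graph with no subgraph in $\mathcal F$. Erdős and Simonovits [6] made the following conjecture about its growth. It is the opening conjecture of Allen, Keevash, Sudakov and Verstraëte [2], and it motivates their notion of a smooth family. See also the survey [7].

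**Conjecture.** For every finite family $\mathcal F$ with $\mathrm{ex}(n,\mathcal F)\to\infty$, there are $\sigma>0$ and a rational $\alpha$ such that $\mathrm{ex}(n,\mathcal F)=(\sigma+o(1))n^\alpha$.

The strongest previous results concern the converse question. Bukh and Conlon [4] showed that for every rational $\alpha\in[1,2]$ some finite family has Turán number $\Theta(n^\alpha)$. In 2026 this was extended to single graphs by an AI-generated proof, reported in [1] and presented in [5]. For 3-uniform hypergraphs, Ruzsa and Szemerédi [11] showed that a pure power law can fail. For graphs, to my knowledge, no finite family was known to violate any part of the conjecture.

**Theorem 1.** For infinitely many primes $m$ there is a finite family $\mathcal F$ of connected bipartite graphs such that
$$n^{\alpha}e^{-O(\sqrt{\log n})}\le \mathrm{ex}(n,\mathcal F)\le O\!\left(\frac{n^{\alpha}}{(\log n)^{1/4}}\right),\qquad \alpha=2-\frac{m}{2m-\frac{11}{3}+\log_2 3}.$$

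By the Gelfond–Schneider theorem, $\alpha$ is transcendental. Moreover, $\mathrm{ex}(n,\mathcal F)$ is not $\Theta(n^c)$ for any real $c$. The power law also fails at rational exponents.

**Theorem 2.** There are a finite family $\mathcal F$ of connected bipartite graphs and a rational $\alpha\in(1,3/2)$ such that $\mathrm{ex}(n,\mathcal F)=n^{\alpha-o(1)}$ and $\mathrm{ex}(n,\mathcal F)=o(n^\alpha)$.

Both results come from a transfer theorem. Fix a prime $p$ and an integer $j\ge1$. A *pattern in dimension $j$* is a Boolean combination $\Phi(w_1,\dots,w_t)$ of polynomial equations over $\mathbb F_p$ in the coordinates of $t$ vectors of length $j$. We require that, over every field $L$ of characteristic $p$,
$$\Phi(w_1,\dots,w_t)\iff\Phi(\lambda w_1+v,\dots,\lambda w_t+v)\qquad(\lambda\in L^*,\ v\in L^j).$$
A set $\Sigma\subseteq L^j$ is *$\Phi$-free* if no tuple from $\Sigma$, with repetitions allowed, satisfies $\Phi$. For $q$ a power of $p$, let $f(q)$ be the largest size of a $\Phi$-free subset of $\mathbb F_q^j$.

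**Theorem 3.** Suppose that $f(q)=q^{\theta+o(1)}$. For infinitely many primes $m$ there are a rational $a>0$ and a finite family $\mathcal F$ of connected bipartite graphs such that
$$\mathrm{ex}(n,\mathcal F)=\Theta\big(nD(n)\big),\qquad D(n)=\max_{q=p^r,\ m\nmid r}\ \min\left\{\frac n{q^m},\ q^af(q)\right\}.$$
Here $a+\theta<m$, and $a=m-j-1$ if $\theta$ is irrational.

For example, some finite family of graphs has a Turán exponent from which one can read off the exponential growth rate of the largest cap sets in $\mathbb F_3^r$.

**Outline.** We take $\mathcal F$ to consist of all small connected bipartite graphs that do not occur in certain point-line incidence graphs over $\mathbb F_{q^m}$. Their point sets are assembled from random translates of a largest $\Phi$-free set (Section 4). The lower bound is then immediate.

For the upper bound, we must show that a graph which looks *locally* like these incidence graphs cannot be much denser. Section 3 shows that such a graph has a large part coordinatised by an actual finite field. Section 5 shows that this field must have a subfield of index $m$, and recovers $\Phi$-free sets over that subfield.

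Section 3 adapts the sum-product method of Bourgain, Katz and Tao [3], using covering numbers in place of cardinalities as in [12]. The counting in Section 5 is in the style of Kővári, Sós and Turán [10].

## 2. Theorems 1 and 2 from Theorem 3

Put $\beta=(a+\theta)/(m+a+\theta)$ and $\eta(q)=f(q)/q^\theta$. A minimum is at most a weighted geometric mean, so
$$\min\{n/q^m,\ q^af(q)\}\le (n/q^m)^\beta\,(q^af(q))^{1-\beta}=n^\beta\eta(q)^{1-\beta}.\tag{1}$$
Some allowed $q$ is within a constant factor of $n^{1/(m+a+\theta)}$. For that $q$,
$$\min\{n/q^m,\ q^af(q)\}=\Omega\big(n^\beta\min\{1,\eta(q)\}\big).\tag{2}$$
It follows that any maximising $q$ is $n^{1/(m+a+\theta)+o(1)}$, and that $D(n)=n^{\beta+o(1)}$.

For Theorem 1, take $p=2$ and $j=2$. Let $\Phi$ say that $(x,y),(x',y'),(x'',y'')$ are not all equal and that $x+y'=x''+y''$. A set is $\Phi$-free exactly when its triples $(x,y,x+y)$ form a tri-colored sum-free set. Kleinberg [8], building on work of Croot–Lev–Pach, Ellenberg–Gijswijt and Fu–Kleinberg, proved that for large $r$
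$$\binom r{\lfloor r/3\rfloor}2^{-\sqrt{16r/3}}\le f(2^r)\le 6\binom r{\lfloor r/3\rfloor}.$$
Thus $\theta=\log_23-\frac23$, and
$$e^{-O(\sqrt{\log q})}\le\eta(q)\le O\big((\log q)^{-1/2}\big).$$
We have $a=m-3$, $\alpha=1+\beta$ and $1-\beta>1/2$. Theorem 1 follows from (1) and (2).

For Theorem 2, regard a subset of $\mathbb F_q^3$ as a 3-partite 3-uniform hypergraph. Let $\Phi$ say that three distinct edges span at most six vertices. By [11], $f(q)=q^{2-o(1)}$ and $f(q)=o(q^2)$. Now $\beta$ is rational and $\eta(q)\to0$, so (1) and (2) give the result.

## 3. Recovering a finite field

We use ultraproducts with respect to a fixed nonprincipal ultrafilter on $\mathbb N$. An *internal* set, graph or field means an ultraproduct of finite ones. Internal maps are defined likewise. An internal set has a size, which is a nonstandard integer. By Łoś's theorem, finite counting arguments apply to internal objects, and the choices made in them can be made internally. The words "finite" and "constant" keep their ordinary meanings.

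The notation of this section is independent of the rest of the paper.

**Proposition 4.** There is an absolute constant $\varepsilon>0$ with the following property. Let $G$ be an internal bipartite graph with at most $n$ vertices, where $n$ is infinite, and with minimum degree at least $d\ge n^{1/2-\varepsilon}$. Let $G^\circ$ be a connected component of $G$ in the ordinary sense. Suppose that $G^\circ$ is a subgraph of the point-line incidence graph of $\mathrm{PG}(2,\mathbb K)$, for some field $\mathbb K$.

Then there are an infinite internal field $K$, embedded as a subfield of $\mathbb K$, an internal set $P$ of points of $\mathrm{PG}(2,K)$, and $g\in\mathrm{PGL}_3(\mathbb K)$, such that $gP$ consists of vertices of $G^\circ$ and
$$d|K|/2\le|P|\le n.$$

Neither $\mathbb K$ nor the embedding of $G^\circ$ is assumed to be internal. In particular, we may not count the solutions of an equation in $\mathbb K$. The null sets in Step 2 are designed to deal with this.

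**Proof.** Put $N=\sqrt n$. Write $X\lessapprox Y$ if $X\le N^{c\varepsilon}Y$ for an absolute constant $c$. We use only finitely many such estimates, and choose $\varepsilon$ small in terms of their constants. All vertices considered lie in $G^\circ$. As $G^\circ$ has no 4-cycle, their degrees are at most $n/(d-1)\lessapprox N$.

### Step 1. Three pencils

Fix a line $\ell_0$ of $G^\circ$. Each neighbour $u$ of $\ell_0$ reaches at least $(d-1)^2$ other points by paths of length two avoiding $\ell_0$. By convexity, some three distinct neighbours $u_1,u_2,u_3$ of $\ell_0$ reach a common internal set $P_0$ of $\gtrapprox N^2$ points in this way.

Let $A_0,B_0,C_0$ be the neighbourhoods of $u_1,u_2,u_3$ with $\ell_0$ removed. Choose coordinates with $\ell_0$ at infinity, so that the lines $a\in A_0$, $b\in B_0$, $c\in C_0$ have equations
$$x=\nu(a),\qquad y=\nu(b),\qquad x+y=\nu(c).$$
The function $\nu$ takes values in $\mathbb K$ and is injective on each of the three sets.

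Each $z\in P_0$ has unique neighbours $a(z),b(z),c(z)$ in these sets, and any two of them determine $z$. Discard the lines of $A_0$ adjacent to fewer than $|P_0|/(2|A_0|)$ points of $P_0$, together with those points. Now every line of $A_0$ is adjacent to $\gtrapprox N$ points of $P_0$. We still have $|P_0|\gtrapprox N^2$, and the sizes of $A_0,B_0,C_0$ are all $\gtrapprox N$ and $\lessapprox N$.

We use the following fact twice.

**(G)** *Let $A_1\subseteq A_0$ be internal with $|A_1|\gtrapprox N$. There are an internal $P'\subseteq P_0$ with $|P'|\gtrapprox N^2$ and $a(P')\subseteq A_1$, and an internal map $a':P'\to A_1$, such that, after an affine change of the $y$-coordinate,*
$$z=\big(\nu(a(z)),\nu(a'(z))\big)\qquad(z\in P').$$

To prove this, start with the $\gtrapprox N^2$ points $z$ having $a(z)\in A_1$. Group them into rows according to $b(z)$. Discard at most half of them so that every remaining row has $\gtrapprox N$ points. Each point has at least $d-2$ neighbours other than $a(z)$ and $b(z)$. Hence some line $\ell$, neither horizontal nor vertical, is adjacent to $\gtrapprox N$ remaining points. These lie in distinct rows. Let $P'$ be the union of those rows, and change $y$ so that $\ell$ has equation $y=x$. Set $a'(z)=a(z^*)$, where $z^*$ is the neighbour of $\ell$ in the row of $z$. This proves (G).

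### Step 2. Null sets

The set $V=A_0\cup B_0\cup C_0$ is an ultraproduct of finite sets $V_i$. Regard the elements of $V_i$ as indeterminates, and let $\mathbb L$ be the ultraproduct of the rational function fields $\mathbb Q(V_i)$. The elements of $V$ are algebraically independent in $\mathbb L$. So $\nu$ extends to a ring homomorphism $\mathbb Z[V]\to\mathbb K$, and then to
$$\mathcal O=\{F_1/F_2:\ F_1,F_2\in\mathbb Z[V],\ \nu(F_2)\ne0\}\subseteq\mathbb L.$$

By a *set in $\mathcal O$* we mean an internal subset of $\mathbb L$ that is contained in $\mathcal O$. These are closed under sums, differences and products. They are also closed under taking reciprocals, provided that $\nu$ vanishes nowhere on the set. A set $X$ in $\mathcal O$ is:

- *null* if $\nu$ vanishes on it;
- *faithful* if $\nu$ is injective on it;
- *small* if $X\subseteq T+Z$, where $Z$ is null and $T$ is a set in $\mathcal O$ with $|T|\lessapprox N$.

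Sums and differences of null sets are null, as is the product of a null set with any set in $\mathcal O$. We write $\equiv$ for equality up to an element of a null set *that does not depend on the variables involved*. The letter $Z$ denotes a null set that may change between statements.

We need three counting principles.

**(R)** *Let $X$ be a set in $\mathcal O$, let $h:W\to\mathcal O$ be an internal map, and let $Z$ be null. Suppose that for each $x\in X$ there are at least $R$ elements $w\in W$ with $x-h(w)\in Z$. Then $X\subseteq T+Z-Z$ with $|T|\le|W|/R$.*

Take for $T$ a maximal subset of $X$ whose sets of representatives $w$ are pairwise disjoint.

**(C)** *If $X+Y\subseteq T+Z$, with $Y$ faithful and $Z$ null, then $X\subseteq T'+Y-Y+Z-Z$ with $|T'|\le|T|/|Y|$.*

For $x\in X$, let $T_x$ be the set of $t\in T$ such that $t+Z$ meets $x+Y$. Since $\nu$ is constant on $t+Z$ and injective on $x+Y$, we have $|T_x|\ge|Y|$. Take for $T'$ a maximal subset of $X$ with pairwise disjoint sets $T_x$.

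**(P)** *Let $Y$ be faithful with $N\lessapprox|Y|\lessapprox N$. Let $\Omega$ be an internal set of pairs $(\sigma,\tau)\in\mathcal O^2$ with $\nu(\tau)\ne0$. Suppose that each $\sigma Y+\tau Y$ is covered by $\lessapprox N$ translates of one fixed null set $Z$. Then each $(\sigma,\tau)\in\Omega$ has $\gtrapprox N^3$ representations*
$$\frac\sigma\tau\equiv\frac{y_1-y_2}{y_3-y_4},\qquad y_i\in Y,\quad y_3\ne y_4.$$

By Cauchy–Schwarz, $\gtrapprox N^3$ quadruples satisfy $\sigma(y_3-y_4)-\tau(y_1-y_2)\in Z-Z$. If $y_3=y_4$, applying $\nu$ shows that $y_1=y_2$. There are only $|Y|^2$ such quadruples. For the others, divide by $\tau(y_3-y_4)$. All the resulting errors lie in a single null set.

### Step 3. An approximate additive group

We use the path lemma underlying the Balog–Szemerédi–Gowers theorem [13, Corollary 6.20]. It says that a bipartite graph of density $\delta$ between $A_0$ and $B_0$ has subsets $A'\subseteq A_0$ and $B'\subseteq B_0$, each of relative size at least $(\delta/2)^{O(1)}$, such that every pair in $A'\times B'$ is joined by at least $(\delta/2)^{O(1)}|A_0||B_0|$ walks of length three.

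Apply it to the graph with edges $(a(z),b(z))$ for $z\in P_0$. The set $\{a(z)+b(z)-c(z):z\in P_0\}$ is null. So a walk from $a$ to $b$ with edges $z_1,z_2,z_3$ gives
$$a+b\equiv c(z_1)-c(z_2)+c(z_3).$$
For fixed $a,b$, distinct walks give distinct triples in $C_0^3$. By (R), $A'+B'$ is small.

Choose an internal map $\pi:A'\times B'\to T$ with $|T|\lessapprox N$ and $\pi(a,b)\equiv a+b$. At least half of all pairs lie in fibres of size at least $|A'||B'|/(2|T|)\gtrapprox N$. Hence there are $b_0\in B'$ and an internal $A\subseteq A'$, with $|A|\ge|A'|/2$, such that $(a,b_0)$ lies in such a fibre for every $a\in A$.

For $a_1,a\in A$, $b\in B'$ and $(x,y)$ in the fibre of $(a,b_0)$,
$$a_1+a+b\equiv\pi(a_1,y)+\pi(x,b)-b_0.$$
By faithfulness, distinct $(x,y)$ give distinct pairs in $T^2$. So (R) shows that $A+A+B'$ is small.

Choose an internal map $\pi'$ on this set, with $\lessapprox N$ values and $\pi'(x)\equiv x$. For $x,x'\in A+A$ we have
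$$x-x'\equiv\pi'(x+b)-\pi'(x'+b)\qquad(b\in B'),$$
and distinct $b$ give distinct pairs of values. Put $H=A-A$. By (R), $H+H=A+A-A-A$ is small.

Now (C), with $Y=-A$, gives $A+A-A\subseteq T_1+H+Z$ with $|T_1|\lessapprox1$. Using this inclusion and its negative, we get
$$H+H\subseteq T_1-T_1+H+Z-Z.\tag{3}$$

### Step 4. Many good multipliers

Call a set $\Xi$ in $\mathcal O$ *good* if there is a single null set $Z$ such that every $\xi\in\Xi$ satisfies
$$\xi H\subseteq T_\xi+H+Z,\qquad |T_\xi|\lessapprox1,$$
with a uniform bound. Negatives and unions of good sets are good. Sums of good sets are good by (3). Products are good because
$$\xi\xi'H\subseteq \xi T_{\xi'}+T_\xi+H+Z+\Xi Z'.$$

If $\Xi$ is good and $\xi\in\Xi$, then $\xi A+A$ lies in a translate of $T_\xi+H+H+Z$. So (P) applies with $Y=A$, and each $\xi\in\Xi$ has $\gtrapprox N^3$ representations
$$\xi\equiv\frac{a_1-a_2}{a_3-a_4},\qquad a_i\in A,\quad a_3\ne a_4.\tag{4}$$
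By (R), **every good set is small**.

Next we find a faithful good set $E$ with $|E|\gtrapprox N$. Apply (G) with $A_1=A$. Call a line outside $A_0\cup B_0$ *rich* if it is adjacent to at least $(d-2)|P'|/(2n)\gtrapprox N$ points of $P'$. At least $(d-2)|P'|/2$ edges join $P'$ to rich lines. Hence some $z_0\in P'$ is adjacent to $\gtrapprox N$ rich lines.

For each such line $\ell$, choose another neighbour $z\in P'$ and put
$$\xi_\ell=\frac{a'(z)-a'(z_0)}{a(z)-a(z_0)}\in\mathcal O.$$
Then $\nu(\xi_\ell)$ is the slope of $\ell$. These slopes are distinct, so $E=\{\xi_\ell\}$ is faithful and $|E|\gtrapprox N$.

Let $A_\ell=\{a(z):z\in P'\text{ adjacent to }\ell\}$. For neighbours $z,z'\in P'$ of $\ell$,
$$\xi_\ell\,(a(z)-a(z'))\equiv a'(z)-a'(z'),$$
since the differences of the two sides, over all $\ell,z,z'$, form an internal set on which $\nu$ vanishes. Thus $\xi_\ell(A_\ell-A_\ell)\subseteq H+Z$.

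The set $H+A_\ell$ lies in the small set $H+A$. So (C) gives $H\subseteq T_\ell+A_\ell-A_\ell+Z'$, with $|T_\ell|\lessapprox1$ and $Z'$ independent of $\ell$. Multiplying by $\xi_\ell$ shows that $E$ is good. Being faithful and small, it also has $|E|\lessapprox N$.

### Step 5. The field

Let
$$\Lambda=\left\{\frac{e_1-e_2}{e_3-e_4}:e_i\in E,\ e_3\ne e_4\right\},\qquad \Lambda^+=E\cup(\Lambda\Lambda+\Lambda+\Lambda).$$
The set $\Lambda$ is symmetric and contains $0$ and $1$. Clearing denominators gives a good set $\Xi$ such that each element of $\Lambda^+$ has the form $\sigma/\tau$, with $\sigma,\tau\in\Xi$ and $\nu(\tau)\neq0$. The pairs obtained in this way form an internal set.

The set $\Xi E+\Xi E$ is good, hence small. By (P) with $Y=E$, there is a null set $Z$ such that each $\xi\in\Lambda^+$ has $\gtrapprox N^3$ representations
$$\xi\in\frac{e_1-e_2}{e_3-e_4}+Z.\tag{5}$$
If $\nu(\xi)=0$, faithfulness forces $e_1=e_2$ in (5). Therefore
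$$\nu(\xi)=0\iff\xi\in Z\qquad(\xi\in\Lambda^+).$$

The right side is an internal condition. So the relations
$$\nu(x)=\nu(y),\qquad \nu(x)+\nu(y)=\nu(z),\qquad \nu(x)\nu(y)=\nu(z)$$
on $\Lambda$ are internal. By (5), $K=\nu(\Lambda)$ is a subring of $\mathbb K$. Identified with the quotient of $\Lambda$ by the first relation, it is an internal integral domain, and hence an internal field.

Put $Q=|K|$. By (5), $\nu$ restricts to an internal injection $E\to K$. Also each element of $K$ is represented by $\gtrapprox N^3$ quadruples from $E$. Thus $N\lessapprox Q\lessapprox N$.

### Step 6. Many points over $K$

Apply (4) to $\Xi=E$. There are $\gtrapprox N^4$ solutions in total, so some fixed $a_2,a_3,a_4$ occur with $\gtrapprox N$ pairs $(\xi,a_1)$. By faithfulness, $a_1$ determines $\xi$. We obtain an internal set $A_1$ of $\gtrapprox N$ elements $a_1$, on which
$$a_1\longmapsto\frac{\nu(a_1)-\nu(a_2)}{\nu(a_3)-\nu(a_4)}$$
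is an internal map into $K$. Apply (G) to $A_1$, and then make this affine change in both coordinates.

Call an internal set of points, or of lines, of $G^\circ$ *coordinatised* if its members are defined over $K$ in these coordinates and the resulting map into $\mathrm{PG}(2,K)$ is internal. We have found a coordinatised set of $\gtrapprox N^2$ points.

Let $X$ be any coordinatised set with $|X|\gtrapprox N^2$. Let $X^+$ be the set of vertices with at least two neighbours in $X$. Taking joins or intersections shows that $X^+$ is coordinatised.

In $\mathrm{PG}(2,Q)$, a set $X$ of points and a set $Y$ of lines have at most $|X||Y|/Q+\sqrt{Q|X||Y|}$ incidences. This is the standard eigenvalue bound; see [14]. Hence
$$d|X|-n\le e_G(X,X^+)\le\frac{|X||X^+|}{Q}+n\sqrt Q.$$
Since $d|X|\gtrapprox N^3$ and $n\sqrt Q\lessapprox N^{5/2}$, we get $|X^+|\ge dQ/2\gtrapprox N^2$. Applying this twice gives a coordinatised set of at least $dQ/2$ points. Let $P$ be its image in $\mathrm{PG}(2,K)$, and let $g$ undo the changes of coordinates. ∎

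## 4. The construction

### Parameters

We may assume that $\theta$ is either irrational or has reduced denominator at least $6$. Otherwise, pass to the pattern in dimension $j+2$ whose free sets are defined by two conditions:

- the projection to the first $j$ coordinates is $\Phi$-free;
- each fibre, viewed as a bipartite graph between two copies of the field, contains no $K_{7,\,7!+1}$.

By [9, 10], the new extremal function is $\Theta(q^{13/7}f(q))$. Its exponent has denominator divisible by $7$, and the factor $q^{13/7}$ is absorbed into $q^a$.

Put $\kappa=j+1-\theta$, so that $1<\kappa\le j+1$. There are infinitely many primes $m$ for which some integer $s$ satisfies
$$m-\tfrac15<s\kappa<m.\tag{6}$$
If $\kappa$ is irrational, this follows from Vinogradov's theorem that $m/\kappa$ is equidistributed modulo $1$ as $m$ runs over the primes. If $\kappa=u/v$ in lowest terms with $v\ge6$, use Dirichlet's theorem to choose $m$ with $mv\equiv1\pmod u$, and take $s=(mv-1)/u$.

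Fix such $m$ and $s$, with $m$ so large that
$$m>(j+1)(j+3),\qquad m>2\kappa+1,\qquad s>j+1,\qquad \beta:=\frac{m-\kappa}{2m-\kappa}>\frac12-\varepsilon.$$
We prove Theorem 3 with $a=m-j-1$. This $\beta$ then agrees with the one in Section 2.

### Admissible sets

Fix an irreducible polynomial of degree $m$ over $\mathbb F_p$. Consider any field extension $K=k(\omega)$ of degree $m$ and characteristic $p$, where $\omega$ is a root of this polynomial. For $y=\sum_{i<m}y_i\omega^i$ with $y_i\in k$, put
$$w(y)=(y_1,\dots,y_j).$$
Let $U$ be the $k$-span of $1,\omega,\dots,\omega^{j+1}$. A *block* is a subset of $K^2$ of the form $\{x\}\times(y+U)$.

Identify $(x,y)$ with $[x:y:1]$, and put $O=[0:1:0]$. A projective line is *vertical* if it contains $O$. A *parametrised line* is a map $h(t)=[\mathbf v+t\mathbf u]$, where $\mathbf u,\mathbf v\in K^3$ are independent. It is determined by its values at any three parameters. If it is non-vertical, its $x$-coordinate $x_h(t)$ is a Möbius transformation of $t$.

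Call $S\subseteq K^2$ *$C$-admissible* if the following hold.

- **(A1)** For any distinct $t_1,\dots,t_{5s}\in K$, the non-vertical parametrised lines $h$ with all $h(t_i)\in S$ give at most $C$ different maps $x_h$.
- **(A2)** For any $x\in K$ and any $t_1,\dots,t_s\in K$ that are distinct modulo $U$, the set $\{y:(x,y+t_i)\in S\text{ for all }i\}$ meets at most $C$ additive cosets of $k$.
- **(A3)** For each non-vertical parametrised line $h$, at most $C$ values $t\in k$ have $h(t)\in S$.
- **(A4)** Among the points $(x,y)$ of $S$ in any one block, the vectors $w(y)$ form a $\Phi$-free set, and $w(y)$ determines $y_{j+1}$.

For fixed $C$, these are first-order properties of $(K,k,\omega,S)$.

If $q=p^r$ with $m\nmid r$, we may take $k=\mathbb F_q$ and $K=\mathbb F_Q$, where $Q=q^m$. Put
$$\rho=f(q)/q^{j+1}=q^{-\kappa+o(1)}.$$

**Lemma 5.** There is a constant $C$ such that, for all sufficiently large such $q$, there is a $C$-admissible set $S_q\subseteq\mathbb F_Q^2$ of size $\rho Q^2$.

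**Proof.** Fix a $\Phi$-free set $\Sigma\subseteq k^j$ of size $f(q)$. For each block $b$, choose a vector $\varphi_b\in k^j$ and a function $\psi_b:k^j\to k$. Make all choices uniformly and independently. Put a point $(x,y)\in b$ into $S$ when
$$w(y)\in\Sigma+\varphi_b\qquad\text{and}\qquad y_{j+1}=\psi_b(w(y)).$$

Then $|S|=\rho Q^2$ and (A4) holds. Each point belongs to $S$ with probability $\rho$, and different blocks are independent. Since $y_0$ is unconstrained, $S$ is invariant under the translations
$$(x,y)\mapsto(x,y+\lambda),\qquad\lambda\in k.\tag{7}$$

Let $R$ be a large constant, and let $C$ be large in terms of $R$. Below, the exponents in the factors $q^{O(1)}$ do not depend on $R$.

*Failure of (A1).* Each tuple $(x_h(t_1),\dots,x_h(t_{5s}))$ has distinct entries. Two different such tuples agree in at most two positions. By the sunflower lemma and the pigeonhole principle, we can find $R$ of the lines and a set $I$ of positions with the following property: their tuples agree on $I$, while all entries outside $I$, across all $R$ tuples, are distinct. Necessarily $|I|\le2$. The points $h(t_i)$ with $i\notin I$ then lie in different blocks.

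Suppose that $I=\varnothing$. There are $O(Q^5)$ parametrised lines. The translations (7) act freely on the non-vertical ones and preserve both $S$ and $x_h$. So we need only consider one line from each orbit, and this case has probability at most
$$q^{O(1)}\big(O(q^{5m-1})\,\rho^{5s}\big)^R.$$

Suppose that $I\ne\varnothing$. Fix $i\in I$ and the common value of $x_h(t_i)$. This leaves $O(Q^4)$ choices for each line. So this case has probability at most
$$q^{O(1)}\big(O(q^{4m})\,\rho^{5s-2}\big)^R.$$

*Failure of (A2).* Suppose first that the solutions $y$ meet at least $Rs^2$ cosets of $U$. Choose greedily $R$ solutions for which all $Rs$ elements $y+t_i$ are distinct modulo $U$. By (7) we may take $y_0=0$ for each of them. This case has probability at most
$$q^{O(1)}(q^{m-1}\rho^s)^R.$$

Otherwise, one coset of $U$ contains $R$ solutions that are distinct modulo $k$. By (A4), their vectors $w(y)$ are distinct. Different indices $i$ give different blocks, so the $Rs$ conditions $(x,y+t_i)\in S$ prescribe $Rs$ different values $\psi_b(w)$. This case has probability at most
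$$q^{O(1)}(q^{j+1}q^{-s})^R.$$

*Failure of (A3).* The affine points of a non-vertical line lie in different blocks. So this has probability at most $q^{O(1)}(q\rho)^R$.

By our choice of parameters, each of the five expressions raised to the power $R$ is at most $q^{-c}$ for some fixed $c>0$ and all large $q$. For a large enough constant $R$, the total failure probability tends to zero. ∎

## 5. Rigidity

Fix $C$ as in Lemma 5. By (6), we can also fix a real number $\gamma$ with
$$\kappa/m<\gamma<1/s.$$

**Proposition 6.** Let $\mathbb K=\Bbbk(\omega)$ be any extension as in Section 4, and let $S\subseteq\mathbb K^2$ be $C$-admissible. Let $K$ be an infinite internal field of size $Q$, embedded as a subfield of $\mathbb K$. Suppose that an internal set $P\subseteq\mathrm{PG}(2,K)$ satisfies $|P|\ge Q^{2-\gamma}$, and that $gP\subseteq S$ for some $g\in\mathrm{PGL}_3(\mathbb K)$.

Then $Q=q^m$, where $q=p^r$ for a nonstandard integer $r$ not divisible by $m$, and
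$$|P|\le(Q+1)\,q^{m-j-1}f(q).$$

**Proof.** Call a point, line or parametrised line *rational* if it is the image under $g$ of one defined over $K$. Identify $P$ with $gP$. Let $\mathbb U$ be the $\Bbbk$-span of $1,\omega,\dots,\omega^{j+1}$.

### Step 1. The point $O$ is rational

Suppose not. Then at most one rational line is vertical. The rational non-vertical parametrised lines therefore form an internal set, of size $(1+o(1))Q^5$. On average, such a line $h$ has at least $Q^{1-\gamma}/2$ parameters $t\in K$ with $h(t)\in P$.

By convexity and averaging, there are distinct $t_1,\dots,t_{5s}\in K$ such that $\Omega(Q^{5-5s\gamma})$ of these lines have all $h(t_i)\in P$. This number is infinite. By (A1), two distinct such lines $h,h'$ satisfy $x_h=x_{h'}$.

They agree at no more than two parameters. So there are two indices $i$ with $h(t_i)\ne h'(t_i)$. For each of them, these two points span the rational vertical line $x=x_h(t_i)$. The two vertical lines are different, a contradiction.

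### Step 2. The field $K$ is not contained in $\Bbbk$

Consider the rational lines through a rational point other than $O$. One of the non-vertical ones contains at least $(|P|-Q-1)/Q$ points of $P$, and hence infinitely many. If $K\subseteq\Bbbk$, a rational parametrisation of this line contradicts (A3).

We deduce that
$$\lambda\mathbb U\cap\mathbb U=\{0\}\quad\text{for some }\lambda\in K^*.\tag{8}$$
Take $\mu\in K\setminus\Bbbk$ and put $J=j+1$. If neither $\mu$ nor $\mu^{J+1}$ satisfies (8), then
$$\mu=A(\omega)/B(\omega),\qquad \mu^{J+1}=A_1(\omega)/B_1(\omega)$$
for nonzero polynomials over $\Bbbk$ of degree at most $J$. We may take $A,B$ coprime. The polynomial $A^{J+1}B_1-B^{J+1}A_1$ vanishes at $\omega$ and has degree at most $J(J+2)<m$, so it is zero. Thus $A^{J+1}\mid A_1$ and $B^{J+1}\mid B_1$. This forces $A$ and $B$ to be constant, contradicting $\mu\notin\Bbbk$.

### Step 3. A large set in finitely many cosets of $K\cap\Bbbk$

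By Step 1, some rational vertical line contains at least $|P|/(Q+1)$ points of $P$. It is not the line at infinity, since $S$ is affine. It has a rational parametrisation $[\mathbf v+t\mathbf u]$ with $[\mathbf u]=O$. This takes the form
$$t\longmapsto(x_0,\ ut+v),\qquad u\in\mathbb K^*,\quad x_0,v\in\mathbb K.$$
Let $X\subseteq K$ be the internal set of parameters of the points of $P$ on this line. Then
$$|X|\ge |P|/(Q+1)\ge Q^{1-\gamma}/2.\tag{9}$$

Suppose that $T\subseteq K$ is internal and that $uT$ meets only finitely many cosets of $\mathbb U$. By (8), the map $(t,t')\mapsto t+\lambda t'$ from $T^2$ to $K$ has fibres of bounded size. Hence
$$|T|=O(\sqrt Q).\tag{10}$$

Start with $Y_0=K$. Given a nonempty internal $Y_{i-1}$, we have
$$\sum_{t\in K}|Y_{i-1}\cap(X-t)|=|Y_{i-1}||X|.$$
So the internal set of $t$ with $|Y_{i-1}\cap(X-t)|\ge|Y_{i-1}||X|/(2Q)$ has size at least $|X|/2$. Since $\gamma<1/2$, (9) and (10) show that this set contains an element $t_i$ for which $ut_i$ differs modulo $\mathbb U$ from $ut_1,\dots,ut_{i-1}$. Put $Y_i=Y_{i-1}\cap(X-t_i)$.

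After $s$ steps we have an internal set $Y=Y_s$ with
$$|Y|=\Omega(Q^{1-s\gamma}).$$
Every $y\in Y$ satisfies $(x_0,\,uy+v+ut_i)\in S$ for all $i$. By (A2), $uY$ meets at most $C$ cosets of $\Bbbk$.

As $Y$ is infinite, it has distinct elements $y,y'$ with $u(y-y')\in\Bbbk$. Divide $X$ and $Y$ by $y-y'$, and multiply $u$ by $y-y'$. We may thus assume that
$$u\in\Bbbk^*,$$
and that $Y$ meets at most $C$ cosets of the field $k=K\cap\Bbbk$.

### Step 4. The subfield $k$ is internal and has index $m$

For a nonempty internal $T\subseteq K$, let $\delta(T)$ be the standard part of $\log|T|/\log Q$. Let $\delta^*$ be the supremum of $\delta(T)$ over all such $T$ that meet finitely many cosets of $k$. By Step 3, $0<\delta^*\le1$. Choose such a $T$ with $\delta(T)>2\delta^*/3$.

If $\lambda\in k$, then $T+\lambda T$ meets finitely many cosets of $k$. Hence $\delta(T+\lambda T)\le\delta^*$.

If $\lambda\in K\setminus k$, then $(t,t')\mapsto t+\lambda t'$ is injective on each product of two cosets of $k$. It therefore has bounded fibres on $T^2$, and $\delta(T+\lambda T)=2\delta(T)>4\delta^*/3$.

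Consequently
$$k=\{\lambda\in K:\ |T+\lambda T|\le Q^{7\delta^*/6}\},$$
which is an internal set.

Since $|k|\ge|Y|/C$, the degree $[K:k]$ is finite. The extension $K/k$ is Galois, being an ultraproduct of finite field extensions of a fixed degree. Therefore
$$[K:k]=[K:K\cap\Bbbk]=[K\Bbbk:\Bbbk].$$
The right side divides the prime $m$, and it exceeds $1$ by Step 2. So $Q=q^m$, where $q=|k|=p^r$.

In particular, $K$ contains a copy of $\mathbb F_{p^m}$, and hence contains $\omega$. As $\omega\notin k$, we have $m\nmid r$. The elements $1,\omega,\dots,\omega^{m-1}$ form a basis both of $K$ over $k$ and of $\mathbb K$ over $\Bbbk$.

### Step 5. Counting

Let $U$ be the $k$-span of $1,\omega,\dots,\omega^{j+1}$. Let $X'$ be the intersection of $X$ with one coset of $U$. Because $u\in\Bbbk^*$, all the points $(x_0,ut+v)$ with $t\in X'$ lie in one block. In the basis of powers of $\omega$, the element $ut+v$ has coordinates $ut_i+v_i$, where $t_i$ and $v_i$ now denote the coordinates of $t$ and $v$.

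By (A4) and the invariance of $\Phi$, the internal set $w(X')\subseteq k^j$ is $\Phi$-free. It therefore has size at most $f(q)$. Also by (A4), $w(t)$ determines $t_{j+1}$ for $t\in X'$. Only $t_0$ remains free, so $|X'|\le qf(q)$.

There are $q^{m-j-2}$ cosets of $U$ in $K$. Hence $|X|\le q^{m-j-1}f(q)$, and (9) completes the proof. ∎

## 6. Proof of Theorem 3

For each $q$ covered by Lemma 5, let $\Gamma_q$ be the incidence graph between $S_q$ and the $Q^2$ non-vertical lines of $\mathbb F_Q^2$. Let $\mathcal F_M$ be the finite family of connected bipartite graphs on at most $M$ vertices that are not subgraphs of any $\Gamma_q$. We show that $\mathcal F=\mathcal F_M$ works for some $M$.

**Lower bound.** Let $n$ be large and let $q$ attain $D(n)$. By Section 2, $q$ is large. Put $b=\min\{|S_q|,\lfloor n/2\rfloor\}$ and choose $b$ points of $S_q$. They have $bQ$ incidences with the $Q^2$ lines, so some $b$ lines account for at least $b^2/Q$ of them.

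Take $\lfloor n/(2b)\rfloor$ disjoint copies of this subgraph. The result is $\mathcal F_M$-free, because the members of $\mathcal F_M$ are connected. Since $|S_q|/Q=q^{m-j-1}f(q)$, for every $M$ we obtain
$$\mathrm{ex}(n,\mathcal F_M)\ge\frac{nb}{4Q}=\Omega(nD(n)).$$

**Upper bound.** We claim that, for some $M$,
$$\mathrm{ex}(n,\mathcal F_M)\le8nD(n)\qquad\text{for all }n\ge M.$$

Suppose not. Passing to a bipartite subgraph and then deleting vertices of low degree, we find for each $M$ an integer $n_M\ge M$ and an $\mathcal F_M$-free bipartite graph $G_M$. It has at most $n_M$ vertices and minimum degree $d_M>4D(n_M)$. Let $G,n,d$ be the ultraproducts of these objects. Then
$$d>4D(n)=n^{\beta+o(1)}\ge n^{1/2-\varepsilon}.\tag{11}$$

Fix a connected component $G^\circ$ of $G$. Each finite connected subgraph of $G^\circ$ occurs in $G_M$ for arbitrarily large $M$. It therefore embeds in some $\Gamma_q$.

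We can designate one side of $G^\circ$ as the points, so that all these embeddings can be chosen to respect the designation. Otherwise, each of the two designations would have a finite obstruction. A finite connected subgraph containing both obstructions would then embed in no $\Gamma_q$.

Now apply the compactness theorem of first-order logic. Use the axioms saying that $\mathbb K=\Bbbk(\omega)$ is an extension as in Section 4 and that $S\subseteq\mathbb K^2$ is $C$-admissible. Add constants for the coordinates of the vertices of $G^\circ$. Add axioms saying that these give distinct points of $S$ and distinct lines, and that adjacent vertices are incident. Every finite set of these axioms is satisfied using some $S_q$. We obtain an embedding of $G^\circ$ in the incidence graph of $\mathrm{PG}(2,\mathbb K)$, with all its points in a $C$-admissible set $S$.

Proposition 4 gives an internal field $K\subseteq\mathbb K$ of infinite size $Q$, an internal set $P\subseteq\mathrm{PG}(2,K)$, and a projective transformation $g$, such that
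$$gP\subseteq S,\qquad dQ/2\le|P|\le n.$$
By (11), $Q\le2n/d\le n^{1-\beta+o(1)}$. Hence
$$d\ge Q^{\beta/(1-\beta)-o(1)}=Q^{1-\kappa/m-o(1)},$$
and so $|P|\ge Q^{2-\gamma}$.

Proposition 6 now applies. It gives $Q=q^m$ with $q=p^r$ and $m\nmid r$, together with the bound on $|P|$. Therefore
$$d\le\frac{2|P|}{Q}\le\min\left\{\frac{2n}{q^m},\ 4q^{m-j-1}f(q)\right\}\le4D(n).$$
This contradicts (11), and Theorem 3 follows. ∎

## 7. What remains open

The compactness argument gives no explicit bound on the size of $\mathcal F$. The proof also uses many forbidden graphs, so it does not settle the version of the conjecture for a single forbidden graph. Finally, $\log\mathrm{ex}(n,\mathcal F)/\log n$ converges in all our examples. We do not know whether it converges for every finite family.
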